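\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\OO}{\mathcal O}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\len}{\operatorname{len}}\newcommand{\Log}{\operatorname{Log}}
\newcommand{\rank}{\operatorname{rank}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}
\newcommand{\bx}{\mathbf x}

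\begin{document}
\title[Dihedral representations in Mordell--Weil groups]
{Prescribed dihedral representations in Mordell--Weil groups of elliptic curves over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rohrlich asked whether a given irreducible Artin representation occurs in the Mordell--Weil group of some elliptic curve. We answer this affirmatively for every odd two-dimensional representation over $\Q$ whose image is dihedral of twice odd order. More generally, let $\chi$ be any ring class character of an imaginary quadratic field $K$ which is tame at $2$ and whose order is not a power of $2$. We construct infinitely many elliptic curves $E/\Q$ for which $L(s,E/K,\chi)$ has a simple zero at $s=1$. The proof identifies a trace of Heegner points modulo $2$ with a trace of elliptic units.
\end{abstract}

\maketitle

\section{Introduction}

If $E$ is an elliptic curve over $\Q$ and $H/\Q$ is a finite Galois extension, then $E(H)\otimes\C$ is a representation of $\Gal(H/\Q)$. Rohrlich \cite{Ro96,Ro97} raised the following question, in which the field $H$ is part of the data.

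\begin{problem}[Rohrlich]\label{prob}
Given $H$ and an irreducible complex representation $\rho$ of $\Gal(H/\Q)$, is there an elliptic curve $E/\Q$ such that $\rho$ occurs in $E(H)\otimes\C$?
\end{problem}

He gave a positive answer when $\rho$ occurs in a permutation representation of degree at most $9$ \cite{Ro97}. Beyond this range the main evidence comes from root numbers, and these do not always help \cite{Ro25}. They do help for
\[
\rho_\chi=\operatorname{Ind}_K^{\Q}\chi,
\]
where $\chi$ is a ring class character of an imaginary quadratic field $K$ and $\chi^2\ne1$. These are exactly the odd irreducible two-dimensional representations with dihedral image. The function $L(s,E,\rho_\chi)=L(s,E/K,\chi)$ has sign $-1$ whenever the conductor of $E$ is a square prime to that of $\rho_\chi$. So the equivariant BSD conjecture predicts a positive answer for every $\rho_\chi$. Rohrlich's theorem confirms it when $\chi$ has order at most $9$.

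For larger order one needs a nonzero Heegner point. The known non-vanishing theorems fix $E$ and vary $\chi$, either in a tower \cite{Ro84,Co,Va} or together with $K$ \cite{MV,BT20}. They do not decide a character given in advance. If we fix $\chi$ and twist $E$, we meet the quadratic twists of an $L$-function of degree four, to which \cite{BFH,MM} do not apply. The converse theorem announced in \cite{OA} concerns $L(s,E)$ and does not apply either.

In this paper we solve Problem \ref{prob} for every $\rho_\chi$ such that $\chi$ is at most tamely ramified above $2$ and its order is not a power of $2$ (Theorem \ref{thm:main}). This includes every nontrivial $\chi$ of odd order, with no condition on $K$ or on the conductor. For the curves we construct, $L(s,E,\rho_\chi)$ has a simple zero and $\rho_\chi$ occurs exactly once. We do not treat characters of $2$-power order, wild ramification at $2$, or real quadratic fields.

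Several ingredients have a history. Detecting Heegner points by modular units goes back to Mazur \cite{Ma} and Gross \cite{Gr}. Kriz and Li \cite{KrL} use Eisenstein congruences for quadratic twists, and Karighattam \cite{Ka} uses the $2$-descent map to compare Heegner points with units of pure cubic fields. Yin \cite{Y47} applied the unbounded denominators theorem to roots of descent functions. The induction over a multiquadratic field is Tian's \cite{Ti}; see also \cite{Su}. The passage from an indivisible trace to a nonzero character component appears in \cite{BT26,Y8}. The choice of primes in Section \ref{sec:primes} follows Kolyvagin \cite{Ko} and Mazur--Rubin \cite{MR}.

\subsection*{Organization of the paper}
The curves, the CM points and the theorems are introduced in Section \ref{sec:main}. In Section \ref{sec:siegel} we compute the $2$-descent map on the modular curve. In Section \ref{sec:trace} we compare traces with character sums. The indivisibility of the traces is the subject of Section \ref{sec:indiv}. The proofs are completed in Section \ref{sec:proof}, and Section \ref{sec:example} treats the curve with $j=1729$.

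\section{The main results}\label{sec:main}

\subsection{The auxiliary curve and the admissible primes}

Put $\omega=e^{2\pi i/3}$ and $k=\overline\F_2$, and let $W$ be the ring of Witt vectors of $k$. Fix an embedding of $\Qb\subset\C$ in an algebraic closure of $W[1/2]$. Characters of odd order then take values in $W$. If an abelian group of odd order acts on $X$ and $\vartheta$ is one of its characters, $X_\vartheta$ denotes the $\vartheta$-eigenspace of $X\otimes W$. This is an exact functor. We write $\len$ for length over $W$.

Let $K$ have discriminant $D_K$ and quadratic character $\varepsilon_K$. Let $\OO_m=\Z+m\OO_K$, with ring class field $H_m$, and put $\OO_{m,p}=\OO_m\otimes\Z_p$. The conductor of a ring class character $\chi$ is the least $m$ such that $\chi$ factors through $\Gal(H_m/K)$. Write $\chi=\chi_o\chi_2$, with $\chi_o$ of odd order and $\chi_2$ of $2$-power order.

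Choose an integer $u$ such that
\begin{equation}\label{eq:u}
u\equiv1\pmod{12},\qquad N=u^2+1728\ \text{ is squarefree},
\end{equation}
and consider
\begin{equation}\label{eq:E}
E=E_u:\quad y^2+xy=x^3+\frac{u-1}{4}x^2-36x-u.
\end{equation}
One computes $c_4=N$, $\Delta=N^2$ and $j=N$. Let $a_m$ be the coefficients of $L(s,E)$.

\begin{lemma}\label{lem:curve}
The curve $E$ has conductor $N^2$ and no complex multiplication, and $a_2$ is odd. The field $F=\Q(E[2])$ is cyclic cubic of conductor $N$, and $2$ splits in $F$.
\end{lemma}

\begin{proof}
The bad primes divide $N$, are at least $5$, and are additive. None of the thirteen rational CM invariants is squarefree. Since $j$ is odd, $E$ is ordinary at $2$. If $e$ runs through the $x$-coordinates of the points of order $2$, then $4e$ runs through the roots of
\begin{equation}\label{eq:cubic}
\Psi(X)=X^3+uX^2-576X-64u,
\end{equation}
whose discriminant is $2^8N^2$. The polynomial $27\Psi((X-u)/3)=X^3-3NX+2Nu$ is Eisenstein at every $p\mid N$. So $F$ is cyclic cubic, tamely ramified at these primes and unramified outside $2N$. Finally $\Psi$ has a simple root modulo $2$.
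\end{proof}

Let $\nu$ be one of the two cubic characters of $F$. It is a primitive Dirichlet character modulo $N$. We also view it as a Galois character, with $\nu(\sigma)=\nu(a)$ if $\sigma$ acts on $\mu_N$ as the $a$-th power. Thus $\nu(\pp)=\nu(\mathrm N\pp)$ for a prime $\pp\nmid N$ of $K$.

Let $\mathcal X$ be a nonempty finite set of ring class characters of $K$. We assume that every $\chi\in\mathcal X$ satisfies:
\begin{itemize}
\item[(H1)] $\chi_o\ne1$, and $\chi_2$ is unramified above $2$;
\item[(H2)] $N$ is prime to $D_K$ and to the conductor of $\chi$;
\item[(H3)] if $\chi$ is ramified at $\pp$ and $\chi_o$ is not, then $\chi_o(\pp)\nu(\pp)\ne1$.
\end{itemize}
For odd $p$ the group $\OO_{p,p}^\times/\Z_p^\times$ is pro-$p$, and so is $\OO_{1,p}^\times/\Z_p^\times$ if $p\mid D_K$. Hence the conductor of $\chi_2$ is squarefree and prime to $2D_K$. If $c$ and $c_o$ are the conductors of $\chi$ and $\chi_o$, it follows that
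\begin{equation}\label{eq:cond}
c/c_o\ \text{ is squarefree and prime to }2c_oD_K.
\end{equation}

Let $H_o/K$ be the extension cut out by all the $\chi_o$, and put $B=H_oF$. By (H2),
\[
G=\Gal(B/K)=\Gal(H_o/K)\times\Gal(F/\Q).
\]
This group has odd order. Let $\Theta$ be the set of its characters which are nontrivial on both factors.

Call a prime $\ell$ \emph{admissible} if it is prime to $2ND_K$ and to the conductors of the $\chi\in\mathcal X$, and its Frobenius class in $\Gal(B(E[4])/\Q)$ contains complex conjugation. Then
\begin{equation}\label{eq:adm}
\ell\text{ is inert in }K,\qquad \ell\OO_K\text{ splits completely in }B,\qquad
a_\ell\equiv\ell+1\equiv0\pmod4.
\end{equation}
An \emph{admissible integer} $n$ is a product of distinct admissible primes, and $r(n)$ denotes their number. Put
\[
n^*=\prod_{\ell\mid n}(-\ell),\qquad K_n=K(\sqrt{-\ell}:\ell\mid n)\subset H_n.
\]
The character $\eta_n$ of $K(\sqrt{n^*})/K$ is a ring class character of conductor $n$. The characters of $\Gal(K_n/K)$ are the $\eta_d$ with $d\mid n$.

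\subsection{The CM points}

Let $Y/\Q$ be the modular curve classifying elliptic curves with a basis of their $N$-torsion. Put $q=e^{2\pi i\tau/N}$ and $\zeta=e^{2\pi i/N}$. The function field $\mathcal F$ of $Y$ consists of the modular functions for $\Gamma(N)$ with expansion in $\Q(\zeta)((q))$. The group $\GL_2(\Z/N\Z)$ acts on $Y$, and it acts on $\Q(\zeta)\subset\mathcal F$ through the determinant \cite[Chapter 6]{Sh}.

The Manin constant of an optimal curve is divisible only by bad primes \cite[Th\'eor\`eme A]{AU}. Since $E[2]$ is irreducible, the optimal curve is linked to $E$ by an isogeny of odd degree. So there is a parametrization $\phi:X_0(N^2)\to E$ with $\phi(\infty)=O$ such that $\Phi_0(\tau)=\phi(\tau/N)$ satisfies
\begin{equation}\label{eq:manin}
\Phi_0^*\frac{dx}{2y+x}=c_\phi\, f\,\frac{dq}q,\qquad f=\sum_{m\ge1}a_mq^m,\qquad c_\phi\text{ an odd integer}.
\end{equation}
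The map $\Phi_0:Y\to E$ is defined over $\Q$ and is invariant under scalar matrices.

Fix a basis $(z_1,z_2)$ of $N^{-1}\OO_K/\OO_K$ with $z_2=1/N$. For $m$ prime to $N$ this group equals $N^{-1}\OO_m/\OO_m$, and we put
\[
\bx_m=(\C/\OO_m,z_1,z_2)\in Y(\Kab).
\]
By \cite[Theorem 5.4]{Sh}, the Artin symbol of a finite idele $t$ sends $\bx_m$ to $(\C/t^{-1}\OO_m,t^{-1}z_1,t^{-1}z_2)$. So $\bx_m$ is defined over the class field $L_m$ of
\[
V_m=\{t\in\widehat\OO_m^\times:t\equiv1\bmod N\}.
\]
We have $H_{mN}\subset L_m$, and $\Gal(L_m/H_{mN})\simeq(\Z/N\Z)^\times/\{\pm1\}$ acts on $\bx_m$ through the scalar matrices. Therefore $\Phi_0(\gamma\bx_m)\in E(H_{mN})$ for all $\gamma\in\GL_2(\Z/N\Z)$.

Let $\ell\nmid mN$ be inert in $K$. The group $\Gal(H_{m\ell N}/H_{mN})=\OO_{1,\ell}^\times/\OO_{\ell,\ell}^\times$ permutes the sublattices of index $\ell$ in $\OO_m$ simply transitively. The Hecke correspondence $T_\ell$ commutes with $\gamma$ and with $Y\to X_0(N^2)$. Hence
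\begin{equation}\label{eq:hecke}
\Tr_{H_{m\ell N}/H_{mN}}\Phi_0(\gamma\bx_{m\ell})=a_\ell\,\Phi_0(\gamma\bx_m).
\end{equation}

For $\chi\in\mathcal X$ of conductor $c$ and admissible $n$, define
\begin{equation}\label{eq:P}
P_\gamma(\chi,n)=\sum_{\sigma\in\Gal(H_{cnN}/K)}(\chi\eta_n)(\sigma)^{-1}\,\sigma\Phi_0(\gamma\bx_{cn})\in E(\Kab)\otimes\Qb.
\end{equation}

\begin{theorem}\label{thm:twist}
Assume \eqref{eq:u} and \textup{(H1)--(H3)}. There are infinitely many admissible $n$ such that, for every $\chi\in\mathcal X$, some $P_\gamma(\chi,n)$ is nonzero. For these $n$ and all $\chi\in\mathcal X$, the quadratic twist $E'$ of $E$ by $n^*$ satisfies
\begin{equation}\label{eq:goal}
\ord_{s=1}L(s,E'/K,\chi)=\dim\bigl(E'(\Kab)\otimes\C\bigr)^\chi=1.
\end{equation}
\end{theorem}

The conditions (H2) and (H3) can be met by a suitable choice of $u$. This gives our answer to Problem \ref{prob}.

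\begin{theorem}\label{thm:main}
Let $K$ be any imaginary quadratic field.
\begin{itemize}
\item[(a)] Let $\chi$ be a ring class character of $K$ which is at most tamely ramified above $2$ and whose order is divisible by an odd prime. There are infinitely many elliptic curves $E'/\Q$, with distinct $j$-invariants, satisfying \eqref{eq:goal}. In particular $\rho_\chi$ occurs exactly once in $E'(\Qb)\otimes\C$.
\item[(b)] Let $H$ be an extension of $K$ of odd degree contained in a ring class field. There are infinitely many elliptic curves $E'/\Q$, with distinct $j$-invariants, satisfying \eqref{eq:goal} for all nontrivial characters of $\Gal(H/K)$ at once. In particular
\[
\rank E'(H)=\rank E'(K)+[H:K]-1.
\]
\end{itemize}
\end{theorem}

Here is the plan of the proof. The form $f$ is Eisenstein modulo $2$, and we show that the $2$-descent map of $E$ pulls back to Siegel units on $Y$ (Propositions \ref{prop:square} and \ref{prop:Phi}). So a trace of Heegner points to $K_n$ maps to a trace of elliptic units. Modulo $2$, each trace is a character sum divided by $2^{r(n)}$ (Proposition \ref{prop:trace}). We choose $n$ so that certain class groups are generated by ramified primes (Proposition \ref{prop:primes}). The class number formula then shows that the sum of units is divisible by exactly $2^{r(n)}$ (Proposition \ref{prop:index}). Hence neither trace is divisible by $2$, and the sum of Heegner points cannot vanish.

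\section{The descent map is given by Siegel units}\label{sec:siegel}

\subsection{A square in the modular function field}

For $v=(a,b)\in(\Z/N\Z)^2$ of order $N$, let $g_v$ be the Siegel function of the point $(a\tau+b)/N$. For $0<a<N$ it equals, up to a root of unity,
\[
q^{NB_2(a/N)/2}\prod_{m\equiv a}(1-\zeta^bq^m)\prod_{m\equiv-a}(1-\zeta^{-b}q^m),
\]
where $m\ge1$, the congruences are modulo $N$, and $B_2$ is the Bernoulli polynomial. We use the following facts from \cite[Chapter 2]{KL}. The function $g_v^{12N}$ lies in $\mathcal F$ and depends only on $\pm v$. Both it and its inverse are integral over $\Z[1/N][j]$. The group $\GL_2(\Z/N\Z)$ permutes these functions through its action on $v$. Since $N$ is odd, $(g_v/g_{v'})^N\in\mathcal F$.

For $i\in\Z/3\Z$, put $s_i(a)=1$ if $\nu(a)=\omega^{i+1}$, $s_i(a)=-1$ if $\nu(a)=\omega^{i+2}$, and $s_i(a)=0$ otherwise. Define
\[
w_i=\prod_{m\ge1}\ \prod_{b\bmod N}(1-\zeta^bq^m)^{s_i(mb)}.
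\]
Up to a root of unity this is the product of the $g_{(a,b)}^{s_i(ab)}$, taken over $(a,b)$ modulo sign. Indeed the power of $q$ cancels because $\sum_bs_i(ab)=0$. For the same reason the exponents have sum zero, so $w_i^N\in\OO(Y)^\times$. An automorphism $\sigma$ of the coefficients with $\nu(\sigma)=\omega$ sends $w_i$ to $w_{i+1}$. Hence $w_i\in1+q\OO_F[[q]]$.

\begin{lemma}\label{lem:dlog}
In $k[[q]]\,dq$ we have $d\log w_i=\lambda_i f\,dq/q$, where one of the three constants $\lambda_i$ is $0$ and the other two are $1$.
\end{lemma}

\begin{proof}
In $k$ we have $s_i=\omega^{-i}\nu+\omega^i\bar\nu$. Writing $\mathfrak g$ for the Gauss sum, we obtain
\[
q\frac{d}{dq}\log w_i=\omega^{-i}\mathfrak g(\nu)\sum_{m,l\ge1}m\nu(m)\bar\nu(l)q^{ml}
+\omega^{i}\mathfrak g(\bar\nu)\sum_{m,l\ge1}m\bar\nu(m)\nu(l)q^{ml}.
\]
Both double sums reduce to $f$, as one sees from the Euler factors. Namely $a_p\equiv\nu(p)+\bar\nu(p)$ for $p\nmid2N$, $a_p=0$ for $p\mid N$, and $a_2\equiv1=\nu(2)$. So $\lambda_i=\omega^{-i}\mathfrak g(\nu)+\omega^i\mathfrak g(\bar\nu)$. These constants lie in $\F_2$, because $2$ splits in $F$. Their sum is zero. They are not all zero, because $\mathfrak g(\nu)\mathfrak g(\bar\nu)=N$ is odd.
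\end{proof}

By the Newton polygon of \eqref{eq:cubic}, the $x$-coordinates of the points of order $2$ have valuations $-2,1,1$ in $W[1/2]$. Number them $e_0,e_1,e_2$ so that $\sigma e_i=e_{i+1}$ when $\nu(\sigma)=\omega$, and so that $e_i\notin W$ for the index with $\lambda_i=0$.

\begin{proposition}\label{prop:square}
For each $i$, the function $(x\circ\Phi_0-e_i)/w_i^N$ is a square in $\mathcal F$.
\end{proposition}

\begin{proof}
Let $t=-x/y$ and put
\[
D_i=\bigl(t^2(x-e_i)\bigr)\circ\Phi_0\big/w_i^N.
\]
We have $t^2x\in1+t\Z[[t]]$, and $t\circ\Phi_0\in q\Z[[q]]$ by the N\'eron mapping property \cite[proof of Proposition 2]{Ed}. Hence $D_i$ has a square root $\sqrt{D_i}\in1+q\OO_F[1/2][[q]]$. These three series are conjugate over $\Q$. We must show that they lie in $\mathcal F$.

\emph{1. The divisor is even.}
The compactification of $Y\otimes_{\Q(\zeta)}W[1/2]$ has a smooth proper model $\mathcal Y$ over $W$ with connected fibres. The cusps give disjoint sections, and the completion along $\infty$ is $W[[q]]$ \cite{KM}. The map $\Phi_0$ extends to $\mathcal Y$, and its reduction is nonconstant by \eqref{eq:manin}.

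Put $D=D_i$ if $e_i\in W$, and $D=4D_i$ otherwise. Then $D\in W[[q]]$. In the first case $x-e_i$ reduces to $x$, and $dx/x$ is the invariant differential in characteristic $2$. In the second case $4(x-e_i)$ reduces to a nonzero constant. In both cases the reduction $\overline D$ is nonzero, and $d\log\overline D=0$ by \eqref{eq:manin} and Lemma \ref{lem:dlog}. Thus $\overline D$ is a square in the function field of $\mathcal Y_k$.

Away from the cusps the divisor of $D$ is even, because that of $x-e_i$ is. The divisor of $\overline D$ is even and the cusps have distinct reductions, so $D$ has even order at each cusp too. Thus $\operatorname{div}D$ is twice a divisor on $\mathcal Y$.

\emph{2. The denominators are bounded.}
Let $h$ be a lift of $\sqrt{\overline D}$ to the local ring of $\mathcal Y$ at the generic point of $\mathcal Y_k$, and write $D=h^2(1+2b)$. Changing $h$ changes $h^2$ by a multiple of $4$. So the rational function $\bar b$ on $\mathcal Y_k$ is independent of $h$.

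At a closed point of $\mathcal Y$ the local ring is factorial, so $D=s^2v$ with $s$ a rational function and $v$ a local unit. The reduction of $v$ is a square, so $v\equiv h_1^2\pmod2$ for a local unit $h_1$. Taking $h=sh_1$ shows that $b$ is regular at that point. Hence $\bar b$ is regular everywhere, and therefore constant.

Apply this at the reduction of $\infty$. There $s\in W[[q]]$, since $s^2=D/v\in W[[q]]$. Also $1+2b$ is a constant times an element of $1+4qW[[q]]$, and such an element is a square in $W[[q]]$. So $\sqrt{D_i}$ is a constant multiple of a series in $W[[q]]$. This holds for all three conjugates. Hence $\sqrt{D_i}$ has bounded denominators.

\emph{3. The level is $N$.}
By step 1, $\sqrt{D_i}$ is a meromorphic modular function for a subgroup of index at most $2$ in $\Gamma(N)$. We remove its poles by multiplying by a polynomial in $j$ over $\Z$ and by a power of the discriminant form. The theorem of Calegari, Dimitrov and Tang says that a modular form for a finite index subgroup of $\operatorname{SL}_2(\Z)$, with coefficients in a number field and bounded denominators, is modular for a congruence subgroup \cite[Theorem 1.0.1 and the comment following it]{CDT}. So the stabilizer of $\sqrt{D_i}$ is a congruence subgroup.

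This stabilizer contains $-1$. It contains every conjugate of $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$, since $D_i$ has even order at the cusps. By Wohlfahrt's theorem \cite{Wo}, a congruence subgroup with these properties contains $\Gamma(N)$. Finally the coefficients of $\sqrt{D_i}$ lie in $F\subset\Q(\zeta)$.
\end{proof}

\subsection{Specialization at the CM points}

For a field $L\supset F$, the descent maps $E(L)\to L^\times/L^{\times2}$ given by $x-e_i$ combine to a homomorphism
\[
\delta:E(L)\longrightarrow L^\times\otimes k,\qquad
\delta(P)=\sum_i\bigl(x(P)-e_i\bigr)\otimes\omega^{-i}.
\]
We write such tensor products additively. For an automorphism $\sigma$ of $L$,
\begin{equation}\label{eq:equiv}
\delta(\sigma P)=\nu(\sigma)^{-1}\sigma\delta(P).
\end{equation}

Put
\[
\mathcal B=\bigl((\Kab)^\times/\text{torsion}\bigr)\otimes W.
\]
This module is torsion-free. Every root of unity is a square in $\Kab$, so $\mathcal B/2\mathcal B=(\Kab)^\times\otimes k$. Let $[v]=g_v^{12N}\otimes\frac1{12N}\in\OO(Y)^\times\otimes\Q$, and let $\epsilon_m\in L_m^\times\otimes\Q$ be the value of $[(0,1)]$ at $\bx_m$.

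\begin{proposition}\label{prop:Phi}
For $m$ prime to $N$, the two elements
\[
\epsilon_m^\pm=\sum_{\sigma\in\Gal(L_m/H_{mN})}\nu(\sigma)^{\mp1}\sigma\epsilon_m
\]
lie in $\mathcal B$. There is a formal combination $\Phi=\sum_\gamma c_\gamma\,\Phi_0\circ\gamma$ with $c_\gamma\in W$ such that, for every such $m$, the class $\delta(\Phi(\bx_m))$ is a nonzero scalar times the class of $\epsilon_m^+$ in $\mathcal B/2\mathcal B$.
\end{proposition}

\begin{proof}
Let $I$ be the module of $W$-valued functions $\varphi$ on the vectors of order $N$ with $\varphi(tv)=\nu(t)\varphi(v)$ for $t\in(\Z/N\Z)^\times$. Put
\[
g(\varphi)=\sum_{v\bmod\pm1}\varphi(v)[v].
\]
The coefficients have sum zero and $(g_v/g_{v'})^N\in\mathcal F$. Hence $g(\varphi)$ lies in $(\OO(Y)^\times/\text{torsion})\otimes W$.

Let $\varphi_1\in I$ be supported on the line $a=0$, with $\varphi_1(0,b)=\nu(b)$. If $\sigma$ acts on $\bx_m$ as the scalar $t$, then $\sigma\epsilon_m$ is the value of $[(0,t)]$ at $\bx_m$. The Weil pairing gives $\nu(\sigma)^{-1}=\nu(t^2)^{-1}=\nu(t)$. So $\epsilon_m^+=g(\varphi_1)(\bx_m)\in\mathcal B$. The same argument with $\bar\nu$ applies to $\epsilon_m^-$.

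Let $\varphi_0(a,b)=\bar\nu(ab)$. In $k$ we have $\sum_i\omega^{-i}s_i=\bar\nu$. So Proposition \ref{prop:square} gives
\begin{equation}\label{eq:delta0}
\delta(\Phi_0)=g(\varphi_0)\quad\text{in }(\mathcal F^\times/\{\pm1\})\otimes k.
\end{equation}
We claim that $\varphi_1$ is a $W$-combination of translates of $\varphi_0$. Both functions are products over $p\mid N$, so we may work modulo one prime $p$, with the nontrivial cubic component $\nu_p$ of $\nu$. Put
\[
\varphi'(a,b)=\sum_{t\in\F_p}\varphi_0\bigl(b+ta,\,b+(t+1)a\bigr).
\]
For $a\ne0$ this is independent of $b$, while $\varphi'(0,b)=p\nu_p(b)$. Choose $d\in\F_p^\times$ with $\nu_p(d)\ne1$. Then
\[
\varphi'(a,db)-\varphi'(a,b)=p\bigl(\nu_p(d)-1\bigr)\varphi_1(a,b),
\]
and the factor is a unit of $W$. This proves the claim.

By the claim, \eqref{eq:equiv} and \eqref{eq:delta0}, there is a combination $\Phi$ with $\delta(\Phi)=g(\varphi_1)$ modulo the class of $-1$. Both sides come from $H^1_{\text{\'et}}(Y,\mu_2)\otimes k$, which injects into $\mathcal F^\times\otimes k$. We may therefore specialize at $\bx_m$, where $-1$ becomes a square. Evaluation at $\bx_m$ permutes the constants $e_i\in\mathcal F$ cyclically, and this multiplies $\delta$ by a power of $\omega$.
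\end{proof}

\section{The traces are divided character sums}\label{sec:trace}

For a character $\xi$ of $\Gal(L_m/K)$, put
\[
z(\xi,m)=\sum_{\sigma\in\Gal(L_m/K)}\xi(\sigma)^{-1}\sigma\epsilon_m\in L_m^\times\otimes\Qb.
\]
Let $\Log$ be the linear extension of $\alpha\mapsto\log|\alpha|^2$. If $\xi\ne1$, Dirichlet's theorem shows that $(\OO_{\Kab}^\times\otimes\Qb)^\xi$ is a line on which $\Log$ is injective.

\begin{lemma}\label{lem:kron}
Let $\psi$ be a ring class character of conductor $m_0$ prime to $N$, and let $\xi=\psi\nu^{\pm1}$. Then $z(\xi):=z(\xi,m_0)$ lies in $(\OO_{\Kab}^\times\otimes\Qb)^\xi$, and
\[
\Log z(\xi)=-L'(0,\xi^{-1}).
\]
If $m_1$ is squarefree and prime to $m_0ND_K$, then $z(\xi,m_0m_1)=\prod_{p\mid m_1}\mathcal E_p(\xi)\cdot z(\xi)$, where
\[
\mathcal E_p(\xi)=\prod_{\pp\mid p}\bigl(1-\xi(\pp)^{-1}\bigr)+\bigl(p-\varepsilon_K(p)\bigr)\xi(p\OO_K)^{-1}.
\]
\end{lemma}

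\begin{proof}
Put $m=m_0m_1$. The divisor of $z(\xi,m)$ is a $\xi$-eigenvector supported above $N$. It vanishes, because $\xi$ is ramified at every prime above $N$. So it suffices to compute $\Log z(\xi,m)$.

For a lattice $\Lambda$ and $z\notin\Lambda$, put $Z(s;z,\Lambda)=\sum_{\alpha\in z+\Lambda}|\alpha|^{-2s}$. Kronecker's second limit formula \cite[Chapter 20]{La}, with the functional equation, says that $Z(0;z,\Lambda)=0$ and $Z'(0;z,\Lambda)=-\log|g(z,\Lambda)|^2$, where $g$ is the Siegel function. By reciprocity, $-\Log z(\xi,m)$ is the derivative at $s=0$ of
\[
\sum_{t\in\widehat K^\times/K^\times V_m}\xi(t)^{-1}|t|^sZ(s;t^{-1}z_2,t^{-1}\OO_m)
=N^{2s}\int_{\widehat K^\times\cap(1+N\widehat\OO_m)}\xi(t)^{-1}|t|^s\,d^\times t.
\]
Here $V_m$ has volume $1$, and we have unfolded using $K^\times\cap V_m=1$.

The integral is an Euler product. At $p\nmid mN$ its factor is the Euler factor $L_p(s,\xi^{-1})$, and at $p\mid N$ it is $1$. For $p\mid m$ we use
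\[
\OO_{m,p}=\OO_{m,p}^\times\sqcup p\,\OO_{m/p,p}.
\]
The first part contributes $1$. If $p\mid m_0$, the second contributes $0$, since $\xi$ is nontrivial on $\OO_{m/p,p}^\times$. If $p\mid m_1$, it contributes $(p-\varepsilon_K(p))\xi(p\OO_K)^{-1}p^{-2s}L_p(s,\xi^{-1})$. The character $\xi$ is ramified at all primes above $m_0N$, and $L(0,\xi^{-1})=0$. Both formulas follow.
\end{proof}

Fix $\chi\in\mathcal X$ of conductor $c$, put $\theta=\chi_o\nu\in\Theta$, and let $R=W[\chi]$. This ring has residue field $k$, and $\chi$ reduces to $\chi_o$. Let $\mathcal A\subset E(\Kab)\otimes R$ be the submodule on which the prime-to-$2$ part of $\Gal(\Kab/K)$ acts by $\chi_o$. The characters of $E[2]\otimes k$ are $\nu^{\pm1}$, and $\chi_o\neq\nu^{\pm1}$ by (H2). So $\mathcal A$ is torsion-free.

For admissible $n$, define the traces to $K_n$ and the character sum
\begin{align*}
y_n&=\sum_{\sigma\in\Gal(H_{cnN}/K_n)}\chi(\sigma)^{-1}\sigma\Phi(\bx_{cn})\in\mathcal A,\\
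z_n&=\sum_{\sigma\in\Gal(L_{cn}/K_n)}\theta(\sigma)^{-1}\sigma\epsilon_{cn}\in\mathcal B,\\
P_n&=\sum_{\sigma\in\Gal(H_{cnN}/K)}(\chi\eta_n)(\sigma)^{-1}\sigma\Phi(\bx_{cn})\in\mathcal A.
\end{align*}
The element $z_n$ lies in $\mathcal B$ because it is a $W$-combination of conjugates of $\epsilon_{cn}^+$. Proposition \ref{prop:Phi} and \eqref{eq:equiv} give
\begin{equation}\label{eq:bridge}
\delta(y_n)\in k^\times\cdot z_n\quad\text{in }\mathcal B/2\mathcal B.
\end{equation}

\begin{proposition}\label{prop:trace}
Let $n$ be admissible and $r=r(n)$.
\begin{itemize}
\item[(a)] $P_n\equiv2^ry_n\pmod{2^{r+1}\mathcal A}$.
\item[(b)] $\mathcal E\,z(\theta\eta_n)\equiv2^rz_n\pmod{2^{r+1}\mathcal B}$ for some $\mathcal E\in W^\times$.
\item[(c)] $z(\vartheta\eta_n)\in2^r\mathcal B$ for every $\vartheta\in\Theta$.
\end{itemize}
\end{proposition}

\begin{proof}
Orthogonality of the $\eta_d$ and \eqref{eq:hecke} give
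\[
2^ry_n=\sum_{d\mid n}\Bigl(\prod_{\ell\mid n/d}a_\ell\Bigr)P_d.
\]
By induction $P_d\in2^{r(d)}\mathcal A$ for $d\ne n$. By \eqref{eq:adm} the corresponding term is divisible by $2^{2r-r(d)}$, hence by $2^{r+1}$. This proves (a).

If $\ell\nmid d$ is admissible, then $\theta\eta_d(\ell\OO_K)=1$, so $\mathcal E_\ell(\theta\eta_d)=\ell+1$. Lemma \ref{lem:kron} applies by \eqref{eq:cond} and gives
\[
2^rz_n=\sum_{d\mid n}\Bigl(\prod_{\ell\mid n/d}(\ell+1)\Bigr)z(\theta\eta_d,cd).
\]
The same induction shows that $z(\theta\eta_n,cn)\equiv2^rz_n\pmod{2^{r+1}\mathcal B}$. Moreover $z(\theta\eta_n,cn)=\mathcal E\,z(\theta\eta_n)$ with $\mathcal E=\prod_{p\mid c/c_o}\mathcal E_p(\theta\eta_n)$. For these primes $p-\varepsilon_K(p)$ is even, so
\[
\mathcal E\equiv\prod_{\pp\mid c/c_o}\bigl(1-\theta(\pp)^{-1}\bigr)\pmod{2W}.
\]
This is a unit by (H3), which proves (b).

For (c), write $\vartheta=\psi\nu^{\pm1}$. Run the same induction with $\theta$ replaced by $\vartheta$ and $c$ by the conductor of $\psi$, using $\epsilon_m^\pm\in\mathcal B$.
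\end{proof}

\section{The non-$2$-divisibility of the traces}\label{sec:indiv}

\subsection{The choice of the admissible primes}\label{sec:primes}

The set $\Theta$ is stable under $\vartheta\mapsto\vartheta^2$, under inversion, and under the action $\vartheta\mapsto\vartheta^\kappa$ of complex conjugation $\kappa\in\Gal(B/\Q)$. Since $(\psi\nu^{\pm1})^\kappa=\psi^{-1}\nu^{\pm1}$, we have
\begin{equation}\label{eq:notself}
\vartheta^\kappa\ne\vartheta\qquad(\vartheta\in\Theta).
\end{equation}
The idempotent of $\Theta$ lies in $\Z_2[G]$, so we may speak of the $\Theta$-part of an $\F_2[G]$-module.

For admissible $n$, let $S'(n)$ be the group of classes $a$ in the $\Theta$-part of $B^\times/B^{\times2}$ such that
\begin{itemize}
\item $a$ has even valuation at every prime not dividing $n$;
\item $a\in\{1,\ell\}\cdot B_\fl^{\times2}$ for all $\ell\mid n$ and all primes $\fl\mid\ell$ of $B$.
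\end{itemize}
Let $S(n)\subset S'(n)$ consist of the classes for which $B(\sqrt a)/B$ is unramified outside $n$. Both groups are finite and stable under $\Gal(B/\Q)$.

\begin{lemma}\label{lem:selmer}
There are infinitely many admissible $n$ with $S(n)=0$.
\end{lemma}

\begin{proof}
Given $n$, we find an admissible prime $\ell\nmid n$ with $S(n\ell)\subset S(n)$, the inclusion being strict unless $S(n)=0$. This suffices. Put $A=S'(n)$.

\emph{1. Every eigenspace of $A$ is nonzero.}
Let $\vartheta\in\Theta$. By \eqref{eq:adm} and Dirichlet's theorem, the $\vartheta$-part of $\OO_B[1/n]^\times$ modulo squares has dimension $r(n)+1$. For each prime $\ell'\mid n$, the $G$-module $\prod_{\fl\mid\ell'}B_\fl^\times/\langle\ell'\rangle B_\fl^{\times2}$ is isomorphic to $\F_2[G]$. So the local conditions amount to $r(n)$ linear conditions, and $A_\vartheta\ne0$.

\emph{2. The choice of $\ell$.}
Decompose $A=\bigoplus A_\Omega$ according to the orbits $\Omega$ of $\Theta$ under squaring and $\kappa$. For each orbit choose a nonzero eigenvector $a_\Omega\in A_\Omega\otimes k$. If $S(n)\ne0$, choose at least one of them in $S(n)\otimes k$. By \eqref{eq:notself}, $a_\Omega+\kappa a_\Omega\ne0$. So there is a homomorphism $h:A\to\F_2$, chosen on each summand separately, whose $k$-linear extension satisfies $h(a_\Omega+\kappa a_\Omega)\ne0$ for all $\Omega$.

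The field $B_1=B(E[4])$ is abelian over $KF$. So $\Gal(B/KF)$ acts trivially on the classes of $B^\times/B^{\times2}$ which become squares in $B_1$. No character of $\Theta$ is trivial on this group. Hence $A$ injects into $B_1^\times/B_1^{\times2}$, and
\[
\Gal\bigl(B_1(\sqrt A)/B_1\bigr)=\operatorname{Hom}(A,\F_2).
\]
By Chebotarev's theorem there is an admissible $\ell\nmid n$ lying under a prime of $B_1(\sqrt A)$ with Frobenius $\kappa h$ over $\Q$. Let $\fl$ be the prime of $B$ under it. The Frobenius over $B$ is $(\kappa h)^2$. So the quadratic residue symbol at $\fl$, written additively, is the functional
\[
h_\fl=h+h\circ\kappa\quad\text{on }A.
\]
It is nonzero on each $a_\Omega$. It is $\kappa$-invariant and defined over $\F_2$, so it is nonzero on $A_\vartheta$ for every $\vartheta\in\Theta$.

\emph{3. Reciprocity.}
Let $a\in S(n\ell)$ and $b\in A$. The Hilbert symbol $(a,b)$ is trivial at the primes not dividing $n\ell$, because $a$ is unramified there and $b$ has even valuation. It is trivial above a prime $\ell'\mid n$, because the residue field is $\F_{\ell'^2}$ and so $(\ell',\ell')=(\ell',-1)=1$. The product formula gives
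\[
\sum_{\sigma\in G}\ord_\fl(\sigma a)\,h_\fl(\sigma b)=0\quad\text{in }\F_2.
\]
Extend this bilinearly over $k$. Take $a\in S(n\ell)_{\vartheta^{-1}}$, and $b\in A_\vartheta$ with $h_\fl(b)\ne0$. Since $|G|$ is odd, we obtain $\ord_\fl(a)=0$ in $k$.

It follows that every element of $S(n\ell)$ has even valuation at all primes above $\ell$. By the local condition it is a square at these primes. Thus $S(n\ell)\subset S(n)\cap\ker h_\fl$, which is a proper subgroup of $S(n)$ unless $S(n)=0$.
\end{proof}

\begin{proposition}\label{prop:primes}
Suppose that $n>1$ and $S(n)=0$. Let $\vartheta\in\Theta$ cut out $M_0/K$, and put $M=M_0(\sqrt{n^*})$. Then $\Cl(M)_\vartheta$ is generated by the $\vartheta$-components of the primes dividing $n$.
\end{proposition}

\begin{proof}
Put $B'=B(\sqrt{n^*})$ and $C=\Gal(B'/B)$. The degree $[B':M]$ is odd, so by taking norms it suffices to prove the statement for $B'$. If it fails, the $\Theta$-part of $H^1(B',\F_2)$ contains a nonzero class which is unramified everywhere and split above $n$. Since $C$ has order $2$, it fixes such a class.

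The groups $H^i(C,\F_2)$ have no $\Theta$-part, because $G$ acts trivially on them. By inflation and restriction, the class comes from a nonzero $a$ in the $\Theta$-part of $B^\times/B^{\times2}$. The extension $B'/B$ is unramified outside $n$, as $n^*\equiv1\pmod4$. Hence so is $B(\sqrt a)/B$. At $\fl\mid\ell\mid n$ we have $a\in\{1,n^*\}B_\fl^{\times2}$, and $n^*/\ell$ is a square in $B_\fl=K_\ell$. So $a\in S(n)$, a contradiction.
\end{proof}

\subsection{The exact divisibility of the elliptic unit}

\begin{proposition}\label{prop:index}
Suppose that $n>1$ and $S(n)=0$, and put $r=r(n)$. Then $z(\theta\eta_n)\notin2^{r+1}\mathcal B$ for every $\theta\in\Theta$.
\end{proposition}

\begin{proof}
Let $\theta$ cut out $M_0/K$, with cyclic group $\Gamma$. Put $M=M_0(\sqrt{n^*})$ and $\Gal(M/K)=\Gamma\times C$, where $C=\langle\iota\rangle$. For a number field $J$, let $U_J$ be its unit group modulo torsion. Let $U^\pm$ be the subgroups of $U=U_M$ on which $\iota=\pm1$. All faithful characters $\vartheta$ of $\Gamma$ belong to $\Theta$, and we treat them together.

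\emph{1. The lower bound.}
Let $\vartheta$ be faithful. The $W$-module $U^-_\vartheta$ is free of rank one, and we claim that it is saturated in $\mathcal B$. An element of its saturation is a $\vartheta\eta_n$-eigenvector in $(L^\times/\text{torsion})\otimes W$, for some finite abelian $L/K$ containing $M$. The odd part of $\Gal(L/K)$ acts trivially on the $2$-power roots of unity. So the element lifts uniquely to an eigenvector in $L^\times\otimes W$. The lift is fixed by $\Gal(L/M)$ and has trivial divisor, so it lies in $\OO_M^\times\otimes W$. This proves the claim.

By Proposition \ref{prop:trace}(c), we can therefore write
\[
W\cdot z(\vartheta\eta_n)=2^{t(\vartheta)}U_\vartheta^-,\qquad t(\vartheta)\ge r.
\]
It suffices to show that the average of $t(\vartheta)$ over the faithful $\vartheta$ is $r$.

\emph{2. The class number formula.}
Choose $\beta\in U^-$ generating $U^-\otimes\Q\simeq\Q[\Gamma]$. For every character $\vartheta$ of $\Gamma$, put
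\[
\beta_\vartheta=\sum_{\sigma\in\Gamma}\vartheta(\sigma)^{-1}\sigma\beta,\qquad
\alpha(\vartheta)=\frac{L'(0,\vartheta^{-1}\eta_n)}{\Log\beta_\vartheta}.
\]
Let $K\subset J\subset M_0$, $J'=J(\sqrt{n^*})$ and $d=[J:K]$. Let $i_J$ be the index of $U_J\oplus\Z[\Gamma]\mathrm N_{M/J'}\beta$ in $U_{J'}$.

In the regulator matrix of this sublattice, add the two columns lying above each place of $J$, except for the place under the omitted column. The matrix becomes block triangular, and the group determinant gives
\[
i_J\operatorname{Reg}_{J'}=2^{d-1}\operatorname{Reg}_J\,\Bigl|\prod_{\vartheta^d=1}\Log\beta_\vartheta\Bigr|.
\]
Comparing the leading terms of $\zeta_{J'}$ and $\zeta_J$ at $s=0$, we find
\[
\prod_{\vartheta^d=1}\alpha(\vartheta)=\pm\frac{2^{d-1}\,|\Cl(J')|\,|\mu(J)|}{i_J\,|\Cl(J)|\,|\mu(J')|}.
\]
Put $X=U/(U_{M_0}\oplus\Z[\Gamma]\beta)$. Since $|\Gamma|$ is odd, the $2$-adic valuation of the right side is a constant independent of $J$ plus
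\[
\sum_{\vartheta^d=1}b(\vartheta),\qquad
b(\vartheta)=1+\len\Cl(M)_\vartheta-\len\Cl(M_0)_\vartheta-\len X_\vartheta.
\]
Apply M\"obius inversion over the divisors $d$ of $|\Gamma|>1$. The constant cancels, so the product of the $\alpha(\vartheta)$ over the faithful $\vartheta$ is a rational number of valuation $\sum_{\vartheta\text{ faithful}}b(\vartheta)$.

For faithful $\vartheta$, Lemma \ref{lem:kron} gives $z(\vartheta\eta_n)=-\alpha(\vartheta)\beta_\vartheta$. So $\alpha(\vartheta)$ is algebraic, and
\[
t(\vartheta)=\ord_2\alpha(\vartheta)+\len\bigl(U_\vartheta^-/W\beta_\vartheta\bigr).
\]
Here $(U_{M_0})_\vartheta=U_\vartheta^+$, since the roots of unity have no $\vartheta$-part. We also have
\[
U_\vartheta/(U_\vartheta^+\oplus U_\vartheta^-)\simeq(1-\iota)U_\vartheta/2U_\vartheta^-,\qquad
H^1(C,U_\vartheta)=U_\vartheta^-/(1-\iota)U_\vartheta,
\]
and the lengths of these two modules add up to $1$. Summing over the faithful characters, we obtain
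\begin{equation}\label{eq:sumt}
\sum_\vartheta t(\vartheta)=\sum_\vartheta\Bigl(\len\Cl(M)_\vartheta-\len\Cl(M_0)_\vartheta+\len H^1(C,U_\vartheta)\Bigr).
\end{equation}

\emph{3. Ambiguous ideals.}
Write $\mathcal I$ and $\mathcal P$ for groups of fractional and principal ideals. Hilbert's Theorem 90 gives $\mathcal P_M^C/\mathcal P_{M_0}\simeq H^1(C,\OO_M^\times)$. For faithful $\vartheta$ we thus have an exact sequence
\[
0\longrightarrow H^1(C,U_\vartheta)\longrightarrow(\mathcal I_M^C/\mathcal P_{M_0})_\vartheta\longrightarrow\Cl(M)_\vartheta\longrightarrow0,
\]
where surjectivity follows from Proposition \ref{prop:primes}. The primes ramified in $M/M_0$ are exactly those above $n$. By \eqref{eq:adm}, $\mathcal I_M^C/\mathcal I_{M_0}\simeq\F_2[\Gamma]^r$. So the middle term has length $\len\Cl(M_0)_\vartheta+r$. Every summand on the right of \eqref{eq:sumt} therefore equals $r$.
\end{proof}

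\section{Proof of the main results}\label{sec:proof}

We use two results on CM points. Let $E/\Q$ be an elliptic curve without complex multiplication, and let $\psi$ be a ring class character of $K$. Consider a parametrization of $E$ by a modular curve over $\Q$, of any level, which sends the cusps to torsion points. Suppose that the image of a point with CM by $K$ has nonzero $\psi$-component in $E(\Kab)\otimes\C$. Then:
\begin{itemize}
\item $L'(1,E/K,\psi)\ne0$, by the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ}, which expresses the height of this component as a multiple of the derivative;
\item $(E(\Kab)\otimes\C)^\psi$ has dimension one, by Nekov\'a\v r \cite[Theorem 3.2]{Ne}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
By Lemma \ref{lem:selmer} there are infinitely many admissible $n>1$ with $S(n)=0$. Fix one, and let $\chi\in\mathcal X$. Propositions \ref{prop:index} and \ref{prop:trace}(b) give $z_n\notin2\mathcal B$. By \eqref{eq:bridge}, $y_n\notin2\mathcal A$. Since $\mathcal A$ is torsion-free, Proposition \ref{prop:trace}(a) shows that $P_n$ has infinite order. After inverting $2$ we have $P_n=\sum_\gamma c_\gamma P_\gamma(\chi,n)$, so some $P_\gamma(\chi,n)$ is nonzero.

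The map $\Phi_0\circ\gamma$ sends the cusps to torsion points by the Manin--Drinfeld theorem. So the two results above apply to $\psi=\chi\eta_n$. Since $N$ is prime to $cnD_K$, the sign of $L(s,E/K,\psi)$ is $-\varepsilon_K(N^2)=-1$. Hence this function has a simple zero at $s=1$. Twisting by $n^*$ gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $u$ modulo a prime $p\ge5$ can be chosen so that $p\nmid N$ and $p$ is either split or inert in $F$, as we wish.

If $p\mid u$, then $p\nmid N$ and $\Psi$ has the root $0$ modulo $p$. So $\nu(p)=1$.

For the other case, note that $\Psi$ has a root in $\F_p$ only if $u$ is a value of
\[
X\longmapsto\frac{576X-X^3}{X^2-64}.
\]
This map of $\mathbb P^1(\F_p)$ to itself sends $\infty$ and $\pm8$ to $\infty$, so it omits some finite value. For $u$ in that class, $\Psi$ is irreducible modulo $p$. Then $p\nmid N$ and $\nu(p)\ne1$.

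Modulo $3$ we have $\Psi=X^3+X^2-1$, so $\nu(3)\ne1$ for every $u$.

(a) The character $\chi$ satisfies (H1). Suppose that $3$ splits in $K$ and $\chi_2$ is ramified above $3$. Then $\chi_2$ restricts to the quadratic character of $\OO_{1,3}^\times/\Z_3^\times\simeq\Z_3^\times$. We multiply $\chi$ by the character of $K(\sqrt{-3})/K$, which removes this ramification, and twist the final curves by $-3$. So we may assume that this case does not occur.

Let $p\ge5$ divide $cD_K$. If $\chi_o$ is unramified and trivial at the primes above $p$, we require $\nu(p)\ne1$. Otherwise we require $p\mid u$. Then (H2) holds. A ring class character takes inverse values at conjugate unramified primes, so (H3) holds above these $p$. If (H3) has to be checked above $3$, then $3$ is inert in $K$, and $\chi_o\nu(3\OO_K)=\nu(3)^2\ne1$.

These requirements hold for all $u$ in a suitable residue class, with $u\equiv1\pmod{12}$. On this class the quadratic polynomial $u^2+1728$ has no fixed prime divisor. So it takes infinitely many squarefree values there, by the classical squarefree sieve \cite{Na}. Apply Theorem \ref{thm:twist} with $\mathcal X=\{\chi\}$ to each such $u$, and recall that $j(E_u)=u^2+1728$. The statement on $\rho_\chi$ follows by Frobenius reciprocity.

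(b) We may assume that $H\ne K$. Let $\mathcal X$ consist of the nontrivial characters of $\Gal(H/K)$. Then (H1) holds and (H3) is empty. We obtain (H2) by taking $u$ divisible by every prime $p\ge5$ which ramifies in $H/\Q$, and conclude as before.
\end{proof}

\section{The example $u=1$, $N=1729$}\label{sec:example}

For $u=1$ we have
\[
E_1:\ y^2+xy=x^3-36x-1,\qquad j=N=1729=7\cdot13\cdot19.
\]
By Theorem \ref{thm:twist}, the twists of this one curve realize every $\rho_\chi$ with $\chi$ of odd order which is unramified at $7$, $13$ and $19$. For instance, let $p\equiv3\pmod4$ be a prime greater than $19$. Let $H$ be the Hilbert class field of $K=\Q(\sqrt{-p})$, whose degree $h$ over $K$ is odd. Then infinitely many quadratic twists $E'$ of $E_1$ satisfy
\[
\rank E'(H)=\rank E'(K)+h-1.
\]

The first terms of the square root in Proposition \ref{prop:square} can be checked by hand. The roots of $\Psi=X^3+X^2-576X-64$ are the Gaussian periods $\pi_i=\sum_{\nu(b)=\omega^i}\zeta^b$. In $\Z_2$ one of them is odd and the other two are divisible by $8$. With $d_i=\pi_{i+1}-\pi_{i+2}$ we have
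\[
w_i=1-d_iq+\frac{d_i^2-3d_i}{2}q^2+\cdots,\qquad e_i=\frac{\pi_i}4.
\]
Since $a_2=-1$ and $a_3=1$, the formal point with logarithm $\sum a_mq^m/m$ has $x=q^{-2}+q^{-1}+O(q)$. The point $\Phi_0$ is an odd multiple of it, so the two have the same descent classes. We find
\[
\sqrt{\frac{q^2(x-e_i)}{w_i}}=1+\frac{1+d_i}{2}\,q+\frac{d_i^2+8d_i-1-\pi_i}{8}\,q^2+\cdots.
\]
When $8\mid\pi_i$, the number $d_i$ is odd and both coefficients lie in $\Z_2$. This agrees with step 2 of the proof of Proposition \ref{prop:square}.

\end{document}
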